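# Exponential mixing implies the central limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a $C^{1+\alpha}$ map of a closed manifold with an absolutely continuous invariant probability measure, or a $C^{1+\alpha}$ diffeomorphism with an SRB measure. We prove that exponential decay of two-point correlations implies the central limit theorem, the weak invariance principle and convergence of all moments. In the absolutely continuous case it also implies the Poisson law for visits to small balls. Neither partial hyperbolicity nor multiple mixing is assumed, and zero Lyapunov exponents are allowed. This answers a question of Dolgopyat, Dong, Kanigowski and Nándori. For general invariant measures we show that the implication is false.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$. Let $f:M\to M$ be $C^{1+\alpha}$, where $0<\alpha\le1$, and let $\mu$ be an invariant probability measure. The system is *exponentially mixing* if, for some $C,\eta>0$,
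$$
|\mu(\phi\cdot\psi\circ f^n)-\mu(\phi)\mu(\psi)|\le Ce^{-\eta n}\|\phi\|_{\rm Lip}\|\psi\|_{\rm Lip}\qquad(n\ge0). \tag{EM}
$$
By the usual approximation argument, one gets an equivalent condition, with a different $\eta$, by using any Hölder or $C^r$ norm.

We consider two classes of measures.

* **(AC)** $\mu$ is absolutely continuous. The map need not be invertible, and the density need only be integrable.
* **(SRB)** $f$ is a diffeomorphism with a positive Lyapunov exponent almost everywhere, and $\mu$ has absolutely continuous conditional measures on unstable manifolds.

### Previous results

Dolgopyat, Dong, Kanigowski and Nándori studied the implications between the standard statistical properties of smooth conservative systems. They left open whether exponential mixing implies the central limit theorem (CLT); see the discussion of Problem 5.2 in the arXiv version of [4].

The strongest known consequence of (EM) alone is qualitative. Dolgopyat, Kanigowski and Rodriguez Hertz [6] proved the Bernoulli property for diffeomorphisms preserving a smooth measure, and Maldonado [12] extended this to SRB measures. The Bernoulli property does not determine the fluctuations of Birkhoff sums.

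To my knowledge, all earlier general proofs of the CLT need an additional hypothesis. The main ones are:

* exponential mixing of all orders, which gives the CLT (Björklund–Gorodnik [2]) and the Poisson law (Dolgopyat–Fayad–Liu [5]);
* geometric structure, such as partial hyperbolicity (Dolgopyat [3]) or a Young tower [14];
* norm estimates on conditional expectations, as in Gordin's martingale method [8].

For instance, the recent CLT of Dong and Qiao [7] for skew products assumes that the fibre action is exponentially mixing of all orders.

### New results

For an observable $\phi$, put $S_n=\sum_{k<n}\phi\circ f^k$. Let $W_n$ be the piecewise linear process on $[0,1]$ with $W_n(k/n)=S_k/\sqrt n$. All distributions are taken with respect to $\mu$.

**Theorem 1.** *Assume (EM), and either (AC) or (SRB). Let $\phi:M\to\mathbb R$ be Hölder with $\mu(\phi)=0$, and put*
$$\sigma^2=\mu(\phi^2)+2\sum_{k\ge1}\mu(\phi\cdot\phi\circ f^k).$$
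*Then $W_n$ converges in law in $C[0,1]$ to $\sigma W$, where $W$ is standard Brownian motion. In particular $S_n/\sqrt n\to\mathcal N(0,\sigma^2)$ in law, and all moments converge. Moreover $\sigma^2>0$ for some $\phi\in C^\infty(M)$.*

The result for flows follows by applying Theorem 1 to the time-one map and the observable $\int_0^1\phi\circ f_t\,dt$.

**Theorem 2.** *Assume (EM) and (AC). For $\mu$-almost every $z$, the point process*
$$\{k\,\mu(B(z,r)):\ k\ge0,\ f^kx\in B(z,r)\}$$
*converges in law, as $r\to0$, to the Poisson process of intensity one.*

Both theorems rest on the asymptotic independence of whole orbit segments. Call $A:M\to\mathbb C$ an *$(a,L)$-statistic* if
$$A(x)=\mathcal A(x,fx,\dots,f^ax),$$
where $|\mathcal A|\le1$ and $\mathcal A$ is $L$-Lipschitz for the maximum metric on $M^{a+1}$.

**Theorem 3.** *Assume (EM), and either (AC) or (SRB). Put $c=\eta/7$ and fix $K\in\mathbb N$. As $g\to\infty$,*
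$$\mu(A\cdot B\circ f^{a+g})-\mu(A)\mu(B)\to0,$$
*uniformly over $a,b\le Kg$, all $(a,e^{cg})$-statistics $A$ and all $(b,e^{cg})$-statistics $B$.*

Some hypothesis on the measure is necessary.

**Theorem 4.** *Let $f$ be a smooth diffeomorphism with a horseshoe conjugate to the full 2-shift. There are an invariant measure $\mu$ satisfying (EM) and $\phi\in C^\infty(M)$, with $\mu(\phi)=0$ and $\mu(S_n^2)=n$, such that $S_n/\sqrt n$ has a non-Gaussian limit point.*

We obtain no rate in Theorem 3. We do not decide whether (EM) implies exponential mixing of all orders for smooth measures, which is asked in [4, 6]. Theorems 1 and 2 show that the two consequences of that property singled out in [6] hold without it.

### Method

Kanigowski and Ravotti [11] pass from mixing to multiple mixing for parabolic flows. They average a correlation over small, almost measure-preserving maps. These maps are invisible to one observable, while the dynamics shears them into large displacements for another. Van der Corput's inequality then lowers the order of the correlation.

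We use this idea, with random translations inserted along the orbit as the perturbations. Section 2 shows that a translation at one time can be absorbed by translations at the neighbouring times, whatever the shear. Averaging then replaces a statistic of the future by a Lipschitz function, without changing its correlation with the past. By (EM), the functions obtained from different sizes of translation are almost orthogonal, and a van der Corput argument gives Theorem 3.

A second ingredient, proved in Section 4, is that (EM) alone bounds all moments of $S_n/\sqrt n$.

## 2. Small noise is invisible

In this section we assume (AC) or (SRB), but not (EM). Limits are taken as the integer $T$ tends to infinity, with all other parameters fixed.

### 2.1. Coordinates

Choose finitely many disjoint open sets of total $\mu$-measure one, each with closure inside a chart. Place their chart images in $\mathbb R^d$ with disjoint closures. This identifies their union with a bounded open set $\Omega\subset\mathbb R^d$, on which the Euclidean and Riemannian norms are uniformly comparable. Put
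$$\Omega_T=\{x\in\Omega:\operatorname{dist}(x,\mathbb R^d\setminus\Omega)>1/T\},$$
so that $\mu(\Omega_T)\to1$.

Let $\pi:\mathbb R^d\to M$ be the identification on $\Omega$ and constant elsewhere. Put $F(y)=f^T(\pi y)$ if this point is in $\Omega$, and $F(y)=0$ otherwise.

By the chain rule there is $\Lambda\ge1$ such that the following hold for large $T$. The maps $f^k$, $0\le k\le T$, are $e^{\Lambda T}$-Lipschitz. If $x,f^Tx\in\Omega_T$, then on the ball $B(x,e^{-2\Lambda T})$ we have $F=f^T$ and
$$
\|DF\|\le e^{\Lambda T},\qquad \|DF(y)-DF(y')\|\le e^{\Lambda T}|y-y'|^\alpha. \tag{1}
$$
In case (SRB) we require the same of $f^{-1}$. Set $q_*=11\Lambda/\alpha$.

The variables $Z,Z_0,Z_1,\dots$ are independent and uniform on the unit ball of $\mathbb R^d$. We write $d_{TV}$ for the total variation distance between laws. If $Z$ is independent of a pair of random vectors $(V,\Delta)$, then
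$$
d_{TV}(V+\Delta+Z,\ V+Z)\le \mathbb E\min(1,C_d|\Delta|). \tag{2}
$$

### 2.2. Splitting a displacement between past and future

**Lemma 5.** *Fix $\theta\in\mathbb R$ and $\varepsilon>0$. Put $P=e^{-\theta T}Df^T(x)$ and $Q=e^{-\theta T}Df^T(f^Tx)$. For all $x$ outside a set of measure $o(1)$, and every $w\in T_{f^Tx}M$, there are vectors $a,b$ with*
$$Qw=QPa+b,\qquad |a|,|b|\le e^{\varepsilon T}|w|.$$

*Proof.* For a linear map between $d$-dimensional Euclidean spaces, put $\ell(P)=\log\det(I+PP^*)\ge0$. Given any composable $P,Q$, put $D=I+PP^*$ and $\Sigma=I+QPP^*Q^*$. Since $D^{-1}\le I$,
$$\det(\Sigma+QQ^*)=\det(I+QDQ^*)=\det D\,\det(D^{-1}+Q^*Q)\le\det D\,\det(I+Q^*Q).$$
Therefore
$$
0\le \ell(\Sigma^{-1/2}Q)\le\ell(P)+\ell(Q)-\ell(QP). \tag{3}
$$

It follows that $l_n=\int\ell(e^{-\theta n}Df^n)\,d\mu$ is nonnegative and subadditive. So $l_n/n$ converges, and $2l_T-l_{2T}=o(T)$.

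For the maps in the statement, the right side of (3) has integral $2l_T-l_{2T}$. By Markov's inequality, $\|\Sigma^{-1/2}Q\|\le e^{\varepsilon T}$ outside a set of measure $o(1)$. Take $b=\Sigma^{-1}Qw$ and $a=P^*Q^*b$. Then $QPa+b=Qw$ and
$$|a|^2+|b|^2=\langle\Sigma b,b\rangle=|\Sigma^{-1/2}Qw|^2.\qquad\square$$

### 2.3. The first translation

The next lemma is the only step in the proof of Theorem 3 that uses (AC) or (SRB).

**Lemma 6.** *Let $s_0>s_1\ge q_*$ and $h_j=e^{-s_jT}$. Let $Y$ have law $\mu$ and be independent of $Z_0,Z_1$. Then*
$$d_{TV}\big(F(Y+h_0Z_0)+h_1Z_1,\ F(Y)+h_1Z_1\big)\to0.$$

*Proof.* In case (AC), $d_{TV}(Y+h_0Z_0,Y)\to0$ by continuity of translations in $L^1$, and the lemma follows.

In case (SRB) we use two standard facts from [1]. First, almost everywhere there is an invariant splitting $E^u\oplus E^{cs}$, and vectors in $E^{cs}$ have nonpositive Lyapunov exponents. Second, the unstable manifolds are immersed $C^{1+\alpha}$ submanifolds tangent to $E^u$. (We decrease $\alpha$ at the outset if necessary.)

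*Linearization.* By dominated convergence we may fix $Z_0=z$. The point $x=f^TY$ has law $\mu$. On $\Omega'_T=\Omega_T\cap f^T\Omega_T$ define
$$v(x)=h_0\,Df^T(f^{-T}x)z,$$
and put $v=0$ elsewhere. Let $r=e^{2\Lambda T}h_1$. By (1), applied to $f$ and $f^{-1}$, the following hold uniformly for $x,x'\in\Omega_T'$:
$$
\begin{gathered}
F(Y+h_0z)=x+v(x)+o(h_1),\qquad |v(x)|\le e^{\Lambda T}h_1=o(r),\\
|v(x)-v(x')|=O\big(h_1e^{\Lambda T}(e^{\Lambda T}r)^\alpha\big)=o(h_1)\quad\text{if }|x-x'|=O(r).
\end{gathered}\tag{4}
$$
By (2), it suffices to show that
$$
d_{TV}(x+v(x)+h_1Z_1,\ x+h_1Z_1)\to0. \tag{5}
$$

*Reduction to one leaf.* Split $z$ along $E^u(Y)\oplus E^{cs}(Y)$. Since $h_0/h_1$ is exponentially small, $\operatorname{dist}(v(x),E^u(x))/h_1\to0$ in $\mu$-measure. It is enough to prove (5) along a subsequence of any given sequence of $T$'s. So we may assume that this convergence holds almost everywhere, and that almost every $x$ lies in $\Omega_T'$ for large $T$.

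Disintegrate $\mu$ along unstable manifolds, and cut each leaf into countably many pieces of graphs. By convexity of $d_{TV}$ and dominated convergence, it suffices to prove (5) when $x=\gamma(u)$. Here $\gamma$ parametrizes a graph over a ball in $\mathbb R^k$, in suitable orthonormal coordinates. Its derivative is bounded and $\alpha$-Hölder, and $u$ has a fixed integrable density.

*Translation along the leaf.* Partition $\mathbb R^k$ into cubes of side $r$. In each cube $C$ choose, if possible, a point $u_C$ with $\gamma(u_C)\in\Omega_T'$. Let $\tau_C$ be the $\mathbb R^k$-component of $v(\gamma(u_C))$, or $0$ if there is no such point. Put $\Theta(u)=u+\tau_C$ for $u\in C$.

The density of $u$ differs from its cube averages by $o(1)$ in $L^1$, and $|\tau_C|=o(r)$. Hence $d_{TV}(\Theta(u),u)\to0$.

For almost every $u$, the vector $v(\gamma(u))$ is within $o(h_1)$ of the tangent space to the graph. By (4), it therefore equals $D\gamma(u)\tau_C+o(h_1)$. Since $|\tau_C|^{1+\alpha}=o(h_1)$, Taylor's formula gives
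$$\gamma(\Theta(u))=\gamma(u)+v(\gamma(u))+o(h_1).$$
Now (2) gives (5). $\square$

### 2.4. Changing the noise one step at a time

A *profile* is a vector $\mathbf s=(s_0,\dots,s_N)$ of positive numbers. It defines noise sizes $h_j=e^{-s_jT}$ and a Markov chain
$$Y_0\sim\mu,\qquad X_j=Y_j+h_jZ_j,\qquad Y_{j+1}=F(X_j).$$
Call $\mathbf s$ *$q$-shadowed* if, for each $T$, the chain can be coupled with a point $x$ of law $\mu$ so that
$$e^{qT}\max_{1\le j\le N}|X_j-f^{jT}x|\to0\quad\text{in probability}.$$

**Lemma 7.** *Let $q\ge q_*$. Suppose that $\mathbf s$ and $\mathbf s'$ differ only in position $j$, and that all their entries are at least $q+3\Lambda$. Assume one of the following:*

1. *$j=N$;*
2. *$j=0$ and $\min(s_0,s_0')>s_1$;*
3. *$0<j<N$, $\ \min(s_j,s_j')>\tfrac12(s_{j-1}+s_{j+1})$, and $|s_{j-1}-s_{j+1}|\le7\Lambda$.*

*If $\mathbf s$ is $q$-shadowed, then so is $\mathbf s'$.*

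*Proof.* Since couplings can be composed, it suffices to couple the two chains so that $e^{qT}\max_{k\ge1}|X_k-X_k'|\to0$ in probability.

In case 1, use the same $Y_0$ and the same $Z_k$ in both chains. In case 2, Lemma 6 lets us make $X_1=X_1'$ with probability $1-o(1)$, and we use the same noise afterwards.

In case 3, write $h_\pm=h_{j\pm1}$ and $\theta=(s_{j-1}-s_{j+1})/2$. Put
$$\bar h=\sqrt{h_-h_+}=e^{\theta T}h_-=e^{-\theta T}h_+.$$
Choose $\varepsilon>0$ with $h_j,h_j'\le e^{-2\varepsilon T}\bar h$.

Call $x$ *good* if $x,f^Tx,f^{2T}x\in\Omega_T$ and the conclusion of Lemma 5 holds at $x$ for the Euclidean norms. By Lemma 5 with $\varepsilon/2$, the good points have measure $1-o(1)$. Since $\mathbf s$ is $q$-shadowed, with probability $1-o(1)$ the point $Y_{j-1}$ is within $e^{-qT}$ of a good point.

Fix such a value $Y_{j-1}=y$ and a nearby good point $x$, and take $P,Q$ from Lemma 5. During the next two steps, all points at which $F$ is evaluated lie within $3e^{(\Lambda-q)T}$ of $x$ or of $F(x)$. On these two balls, $DF$ differs from its value at the centre by at most $\kappa=3e^{(2\Lambda-\alpha q)T}$. Hence, for $|z|,|w|\le1$,
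$$F\big(F(y+h_-z)+\bar hw\big)=F(F(y))+h_+\big(QPz+Qw+\Delta(z,w)\big),$$
where
$$|\Delta|\le\kappa\,(2e^{\Lambda T}h_-+\bar h)/h_+\le3\kappa e^{8\Lambda T}\le9e^{-\Lambda T}.$$

Condition also on $Z_j$, and put $w=h_jZ_j/\bar h$. Then $Qw=QPa+b$ with $|a|,|b|\le e^{-\varepsilon T}$. Thus
$$\frac{X_{j+1}-F(F(y))}{h_+}=QP(Z_{j-1}+a)+Z_{j+1}+b+\Delta(Z_{j-1},w).$$
Apply (2) to $Z_{j+1}$ to remove $b+\Delta$, and then to $Z_{j-1}$ to remove $a$. The law of the right side is within $o(1)$ in total variation of that of $QPZ_{j-1}+Z_{j+1}$, uniformly in $y$ and $Z_j$. The same holds with $h_j'$ in place of $h_j$.

Now couple the chains as follows. Let them agree up to $Y_{j-1}$. Given $Y_{j-1}$, couple $X_{j+1}$ and $X'_{j+1}$ maximally, and sample the intermediate variables from their conditional laws. Use the same noise afterwards.

With probability $1-o(1)$ we have $X_k=X_k'$ for all $k\ne j-1,j$. At those two indices the distance is at most $2(e^{\Lambda T}h_-+\bar h)=o(e^{-qT})$. $\square$

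Fix $J\ge1$, put $N=2J$, and define profiles
$$\mathbf s(t,u)_j=t+1-\frac{j^2}{N^2}+u\,\mathbf 1_{\{j\le J\}}.$$

**Lemma 8.** *If $q\ge q_*$, $t\ge q+3\Lambda$ and $0\le u\le5\Lambda$, then $\mathbf s(t,u)$ is $q$-shadowed.*

*Proof.* Take $t'>\max(t,q+(N+3)\Lambda)$. For the profile $\mathbf s(t',0)$, put $x=Y_0$. With probability $1-o(1)$, all the points $f^{jT}x$, $j\le N$, lie in $\Omega_T$. In that case (1) gives, by induction,
$$|X_j-f^{jT}x|\le(j+1)e^{(j\Lambda-t')T}.$$
So $\mathbf s(t',0)$ is $q$-shadowed.

Lower $t'$ to $t$ in steps of size at most $1/(2N^2)$, performing each step one coordinate at a time. At the start of a step, $s_0-s_1$ and all the numbers $s_j-\frac12(s_{j-1}+s_{j+1})$ equal $N^{-2}$. They stay positive during the step, so Lemma 7 applies to every change.

Next raise the second parameter from $0$ to $u$ in the same way. Only coordinates $j\le J$ change, and for these the same numbers are at least $N^{-2}$ at the start of each step. Throughout, any two entries differ by at most $7\Lambda$. So Lemma 7 applies again.

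The total number of changes is finite and independent of $T$. $\square$

## 3. Independence of orbit segments

**Proposition 9.** *Assume (AC) or (SRB), and fix $s\ge q_*$ and $J\ge1$. For large $T$, to every $(JT,e^{sT})$-statistic $B$ one can associate $G:M\to\mathbb C$ with*
$$|G|\le1,\qquad \operatorname{Lip}G\le e^{(s+6\Lambda)T},$$
*such that*
$$\mu(A\cdot B\circ f^a)=\mu(A\cdot G\circ f^a)+o(1).$$
*The error is uniform in $B$, in $0\le a\le JT$, and in all $(a,e^{sT})$-statistics $A$.*

*Proof.* Replacing $A$ by $A\circ f^{JT-a}$, we may assume $a=JT$.

Given $x_1,\dots,x_J\in\mathbb R^d$, form a point of $M^{JT+1}$ by concatenating the segments $(\pi x_l,\dots,f^{T-1}\pi x_l)$ and appending $f^T\pi x_J$. Let $\hat A$ and $\hat B$ be the values at this point of the functions $\mathcal A$ and $\mathcal B$ that define $A$ and $B$. Near points of $\Omega_T$, an error $o(e^{-(s+\Lambda)T})$ in the $x_l$ changes $\hat A$ and $\hat B$ by $o(1)$.

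Put $t=s+4\Lambda$ and run the chain with profile $\mathbf s(t,5\Lambda)$. By Lemma 8 it is $(s+\Lambda)$-shadowed. By invariance of $\mu$,
$$\mu(A\cdot B\circ f^{JT})=\mathbb E\big[\hat A(X_1,\dots,X_J)\,\hat B(X_{J+1},\dots,X_{2J})\big]+o(1).$$

Let $\hat G(y)$ be the expectation of $\hat B(X_{J+1},\dots,X_{2J})$ for the chain started from $Y_{J+1}=y$. It is the average, over the ball of radius $h_{J+1}$ about $y$, of a function bounded by one. So $|\hat G|\le1$ and $\operatorname{Lip}\hat G=O(e^{(t+1)T})$. By the Markov property,
$$
\mu(A\cdot B\circ f^{JT})=\mathbb E\big[\hat A(X_1,\dots,X_J)\,\hat G(F(X_J))\big]+o(1). \tag{6}
$$

The right side of (6) involves only the noise at indices $j\le J$. There our profile agrees with $\mathbf s(t+5\Lambda,0)$, which is $(t+2\Lambda)$-shadowed by Lemma 8. In this finer coupling, $F(X_J)$ is within $o(e^{-(t+\Lambda)T})$ of $f^{(J+1)T}x$, in probability. Since $\Lambda\ge1$, the right side of (6) equals $\mu(A\cdot\hat G\circ f^{JT})+o(1)$.

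Finally put
$$G(y)=\min\big(1,T\operatorname{dist}(y,\mathbb R^d\setminus\Omega)\big)\,\hat G(y)$$
on $\Omega$, and $G=0$ on the rest of $M$. This function equals $\hat G$ on $\Omega_T$, and its Lipschitz constant on $M$ is $O(e^{(s+5\Lambda)T})$. The couplings do not depend on $A$ or $B$, so all errors are uniform. $\square$

**Proof of Theorem 3.** Replacing $B$ by $(B-\mu(B))/2$, assume $\mu(B)=0$. Fix $R\in\mathbb N$. Choose an integer $m$ so large that $s:=2cm\ge q_*$ and $6\Lambda R\le cm$. Put
$$T=\lfloor g/m\rfloor,\qquad J=2(K+1)m,\qquad s^{(k)}=s+6\Lambda(k-1).$$
For large $g$ we have $JT\ge(K+1)g$, $\ cg\le sT$ and $s^{(R+1)}T\le3cg$.

For $1\le k\le R$, let $G_k$ be the function that Proposition 9, with parameter $s^{(k)}$, associates to the statistic $B\circ f^g$. Then
$$
\mu(A\cdot B\circ f^{a+g})=\mu(A\cdot G_k\circ f^a)+o(1),\qquad \operatorname{Lip}G_k\le e^{s^{(k+1)}T}. \tag{7}
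$$
Let $H$ be the function associated to $B$ itself, with parameter $s^{(R)}$. Then $\operatorname{Lip}H\le e^{3cg}$. Testing against the constant $1$ gives $\mu(H)=o(1)$.

Let $k<l\le R$. By (7), $\overline{G_k}$ is a $(0,e^{s^{(l)}T})$-statistic, and hence also a $(g,e^{s^{(R)}T})$-statistic. Use the defining property of $G_l$, then that of $H$, and then (EM):
$$\mu(\overline{G_k}\,G_l)=\mu(\overline{G_k}\cdot B\circ f^g)+o(1)=\mu(\overline{G_k}\cdot H\circ f^g)+o(1)=O(e^{(6c-\eta)g})+o(1)=o(1).$$

Average (7) over $k$ and apply the Cauchy–Schwarz inequality:
$$|\mu(A\cdot B\circ f^{a+g})|\le\Big\|\frac1R\sum_{k=1}^RG_k\Big\|_2+o(1)\le R^{-1/2}+o(1).$$
Since $R$ is arbitrary, the theorem follows. $\square$

**Corollary 10.** *Under the hypotheses of Theorem 3, let $\phi_n$ be real functions with $\operatorname{Lip}\phi_n\le n^{O(1)}$. Fix disjoint compact intervals $I_1,\dots,I_m\subset[0,\infty)$, and put $V_l=\sum_{k\in nI_l\cap\mathbb Z}\phi_n\circ f^k$. For all real $\tau_1,\dots,\tau_m$,*
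$$\mu\Big(\prod_le^{i\tau_lV_l}\Big)-\prod_l\mu(e^{i\tau_lV_l})\to0\qquad(n\to\infty).$$

*Proof.* Apply Theorem 3 to each of the $m-1$ gaps in turn. The gaps have length comparable to $n$, and the Lipschitz constants are polynomial in $n$. $\square$

## 4. Moment bounds

The next lemma holds for every invariant measure.

**Lemma 11.** *Assume (EM), and let $\phi$ be Hölder with $\mu(\phi)=0$. Then $\|S_n\|_p\le C_p\sqrt n$ for every $p<\infty$.*

*Proof.* The case $p=2$ follows from summability of correlations. Let $p\ge4$ be a power of two, and assume the bound for $p/2$.

Put $\xi_i=|S_n|\circ f^{in}$. Since $f$ is Lipschitz, the Hölder norm of $|S_n|^{p/2}$ grows at most exponentially in $n$. By the Hölder form of (EM), there is $k_0$, independent of $n$, such that
$$
\mu(\xi_i^{p/2}\xi_j^{p/2})\le\|S_n\|_{p/2}^{p}+C\le C'n^{p/2}\qquad\text{whenever }|i-j|\ge k_0. \tag{8}
$$

We now use a dichotomy in the spirit of the Hoffmann-Jørgensen inequality. Among $\xi_0,\dots,\xi_{m-1}$, let $\xi_i$ be the largest. Fewer than $2k_0$ indices $j$ satisfy $|i-j|<k_0$. For every other index, $\xi_j\le\sqrt{\xi_i\xi_j}$. So, pointwise,
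$$|S_{mn}|\le2k_0\max_{i<m}\xi_i+\sum_{i,j<m,\ |i-j|\ge k_0}\sqrt{\xi_i\xi_j}.$$
Taking $L^p$ norms and using (8),
$$\|S_{mn}\|_p\le2k_0m^{1/p}\|S_n\|_p+Cm^2\sqrt n.$$

Fix $m\ge2$ with $2k_0m^{1/p}\le\sqrt m/2$, and put $u_n=\|S_n\|_p/\sqrt n$. Since $\phi$ is bounded, we get $u_n\le\frac12u_{\lfloor n/m\rfloor}+C''$ for all $n\ge m$. Hence $(u_n)$ is bounded. $\square$

## 5. Proof of Theorem 1

We use Bernstein's method of blocks and gaps.

**Independence of increments.** Approximate $\phi$ within $1/n$, uniformly, by a function whose Lipschitz constant is polynomial in $n$. This changes $W_n$ by $O(n^{-1/2})$. By Corollary 10, the increments of $W_n$ over fixed disjoint closed intervals are asymptotically independent.

Shrinking an interval by $\delta$ changes its increment by $O(\sqrt\delta)$ in $L^2$. Letting $\delta\to0$, we get asymptotic independence for intervals with disjoint interiors.

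**Gaussian increments.** Summability of correlations gives $\mu(S_n^2)/n\to\sigma^2$. Divide an interval of length $t$ into $m$ equal parts. The increment over each part has mean zero and variance $\sigma^2t/m+o(1)$. By Lemma 11, its third absolute moment is $O(m^{-3/2})$, uniformly in $n$. So the characteristic function of the whole increment at $\tau$ is
$$\Big(1-\frac{\tau^2\sigma^2t}{2m}\Big)^m+O(m^{-1/2})+o(1).$$
Let $n\to\infty$ and then $m\to\infty$. The limit is $e^{-\tau^2\sigma^2t/2}$. Thus the finite-dimensional distributions of $W_n$ converge to those of $\sigma W$.

**Tightness and moments.** Lemma 11 gives $\mu(|W_n(t)-W_n(t')|^4)\le C|t-t'|^2$. Kolmogorov's criterion gives tightness in $C[0,1]$. The same lemma makes every power of $S_n/\sqrt n$ uniformly integrable, so all moments converge.

**Nondegeneracy.** Embed $M$ smoothly in a Euclidean space. Some coordinate function $\xi$ has nonzero derivative on a set of positive measure, the derivative being taken along $E^u$ in case (SRB). Then $\xi_*\mu$ has a nonzero absolutely continuous part. By Lebesgue differentiation there is $a\in\mathbb R$ such that $r^{-1}\mu\{|\xi-a|<r\}$ has a finite positive limit as $r\to0$.

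Let $\psi=\beta((\xi-a)/r)$, where $\beta\ge0$ is smooth and compactly supported, with $\beta(0)>0$. Then $\mu(\psi^2)\ge c_1r$ for some $c_1>0$, while $\mu(\psi)=O(r)$ and $\|\psi\|_{\rm Lip}=O(1/r)$.

Since $\psi\ge0$, the covariance of $\psi$ and $\psi\circ f^k$ is at least $-O(r^2)$. By (EM), the covariances with $k>4\eta^{-1}|\log r|$ sum to $O(r^2)$. So for $\phi=\psi-\mu(\psi)$ and small $r$,
$$\sigma^2\ge c_1r-O(r^2|\log r|)>0.\qquad\square$$

## 6. Proof of Theorem 2

**Short returns.** This step is a standard argument; compare Saussol [13]. Let $0<\varepsilon<\eta/(d+2)$ and $\delta=e^{-\varepsilon k}$. The sets
$$E_L=\{x:\mu(B(x,r))\le Lr^d\text{ for all }r>0\}$$
exhaust $M$ up to a null set. Cover $E_L$ by $O(\delta^{-d})$ balls of radius $\delta$ centred in $E_L$. For each ball, apply (EM) to a bump function equal to $1$ on the doubled ball and supported in the tripled ball. This gives
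$$\mu\{x\in E_L:\operatorname{dist}(f^kx,x)\le\delta\}\le C\delta^{-d}\big(L^2\delta^{2d}+\delta^{-2}e^{-\eta k}\big),$$
which is summable in $k$.

By Borel–Cantelli, almost every $x$ satisfies $\operatorname{dist}(f^kx,x)>e^{-\varepsilon k}$ for all large $k$. In particular almost every point is nonperiodic.

Fix $K>(2d+4)/\eta$ and take $\varepsilon<1/K$. Then for almost every $x$ there is $l\in\mathbb N$ such that
$$\operatorname{dist}(f^kx,x)>2r\qquad\text{for all }r<1/l\text{ and }1\le k\le K|\log r|.$$
Apply the Lebesgue density theorem to the set of such $x$, for each $l$. For almost every $z$, writing $B=B(z,r)$ and $p=\mu(B)$, we obtain
$$
\mu\{x\in B:f^kx\in B\text{ for some }1\le k\le K|\log r|\}=o(p). \tag{9}
$$
We may also assume that $p/r^d$ has a finite positive limit.

**Long returns.** Choose $\psi$ with $\mathbf 1_B\le\psi\le\mathbf 1_{B(z,r+r^2)}$ and $\operatorname{Lip}\psi\le r^{-2}$. Then $\mu(\psi-\mathbf 1_B)=o(p)$. By (EM), uniformly for $k>K|\log r|$,
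$$
\mu(B\cap f^{-k}B)\le(1+o(1))p^2. \tag{10}
$$

**Conclusion.** Let $V$ count the points of the process in an interval of length $t$. Then $\mu(V)=t+o(1)$. The number $(V-1)_+$ counts the visits that are followed by another visit in that interval. So (9) and (10) give $\mu((V-1)_+)\le t^2+o(1)$. Hence
$$\mu(e^{i\tau V})=1+t(e^{i\tau}-1)+O(t^2)+o(1).$$

Replacing $\mathbf 1_B$ by $\psi$ changes a count by $o(1)$ in $L^1$. Shrinking its interval by $\delta$ changes it by $O(\delta)+o(1)$. So Corollary 10, with $n=1/p$, shows that counts in disjoint intervals are asymptotically independent.

Divide each interval into $m$ equal parts, and let $r\to0$ and then $m\to\infty$. The counts converge jointly to independent Poisson variables whose means are the lengths of the intervals. $\square$

## 7. Proof of Theorem 4

Pairwise independent stationary sequences can fail the CLT, as Janson [10] showed. We need independence of long windows as well, and obtain it from Riesz products.

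Let $\mathcal C$ be the class of shift-invariant probability measures $\nu$ on $\{\pm1\}^{\mathbb Z}$ with $\nu(\omega_0)=0$ and the following property:

**(P)** The coordinates in two disjoint intervals are independent whenever both diameters are at most $1/40$ of the distance between the intervals.

In particular the $\omega_k$ are pairwise independent. Call $\nu$ *$R$-dependent* if the coordinates in any two sets at distance greater than $R$ are independent.

**Lemma 12.** *Let $\nu\in\mathcal C$ be $R$-dependent, with $R\ge1$. For all large $n$ there is a $40n$-dependent $\nu'\in\mathcal C$ which agrees with $\nu$ on the coordinates $[0,n)$ and satisfies $\nu'(S^3)\ge n^{3/2}$, where $S=\sum_{0\le k<1000n}\omega_k$.*

*Proof.* Take $n>10R$. Let $g_k$ be the function $\frac12\operatorname{sign}(\omega_k+\dots+\omega_{k+n-1})$ minus its $\nu$-mean, so $|g_k|\le1$. Put $\Gamma_k=g_kg_{k+3n}g_{k+6n}$. The three intervals on which its factors depend are the *blocks* of $k$.

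Let $U_k$, $k\in\mathbb Z$, be independent uniform variables on $[0,1]$. Call $k$ a *mark* if $U_k$ is the largest of the $U_j$ with $|j-k|\le10n$. This has probability $1/(20n+1)$. The blocks of all the marks are at mutual distances greater than $2n$.

For a function $\Phi$ of the coordinates in a finite set $V$, define
$$\nu'(\Phi)=\lim_{l\to\infty}\mathbb E\,\nu\Big(\Phi\prod_{\text{marks }k,\ |k|\le l}(1+\Gamma_k)\Big).$$
Call a mark *active* for $V$ if each of its three blocks is within distance $R$ of $V$. The factor of an inactive mark can be deleted, because one of its three functions $g$ has mean zero and is independent of everything else in the integrand. So the limit is attained for finite $l$. Since $1+\Gamma_k\ge0$, it defines a shift-invariant probability measure.

The active marks for $V$ and their blocks involve only variables $U_j$ and $\omega_j$ within $12n$ of $V$. If two sets are more than $40n$ apart, a mark active for their union is active for one of them. Hence $\nu'$ is $40n$-dependent.

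An interval of diameter at most $n$ is within $R$ of at most one block. So no mark is active for a union of two such intervals, and $\nu'=\nu$ on that union. This gives (P) at distances at most $40n$. At larger distances (P) follows from $40n$-dependence.

For a set of three coordinates, at most one mark is active, and then exactly one of the coordinates is near each of its blocks. Expanding $S^3$ and using $R$-dependence gives
$$\nu'(S^3)=\nu(S^3)+\frac6{20n+1}\sum_{k\in\mathbb Z}\nu(Sg_k)\,\nu(Sg_{k+3n})\,\nu(Sg_{k+6n}).$$
Here $\nu(S^3)=O(nR^2)$.

Only coordinates within $R$ of $[k,k+n)$ contribute to $\nu(Sg_k)$. So $|\nu(Sg_k)|\le\sqrt{2n}$ by pairwise independence. If $[k,k+n)\subset[0,1000n)$, then for large $n$
$$\nu(Sg_k)=\tfrac12\,\nu\big(|\omega_0+\dots+\omega_{n-1}|\big)+O(R)\ge\tfrac13\sqrt n.$$
Here we used the CLT for bounded stationary $R$-dependent sequences [9] and the inequality $\frac12\sqrt{2/\pi}>\frac13$.

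Thus the terms with $0\le k\le993n$ are each at least $n^{3/2}/27$. At most $4n$ other terms are nonzero, and each has modulus at most $(2n)^{3/2}$. The sum is therefore at least $25n^{5/2}$, which proves the lemma. $\square$

Start with the uniform Bernoulli measure $\nu_0$. Apply Lemma 12 repeatedly, with scales $n_{j+1}\ge1000n_j$, to get $\nu_1,\nu_2,\dots$. These converge to a measure $\mu\in\mathcal C$ that agrees with $\nu_j$ on $[0,1000n_j)$. Transfer $\mu$ to the horseshoe.

The coding map is Hölder. So a Lipschitz function $\psi$ on $M$ is, on the horseshoe, within $Ce^{-\kappa n}\|\psi\|_{\rm Lip}$ of a function of the coordinates in $[-n/100,n/100]$, for some $\kappa>0$. By (P), this window is independent of its translate by $n$. This proves (EM).

The function $\omega_0$ is locally constant on the horseshoe, so it extends to some $\phi\in C^\infty(M)$. It has mean zero, and $\mu(S_n^2)=n$. Along $n=1000n_j$, the third moment of $S_n/\sqrt n$ is at least $1000^{-3/2}$. The fourth moments are bounded by Lemma 11. So every limit law along this sequence has mean zero and positive third moment, and is not Gaussian. $\square$
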